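\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\les}{\lesssim}
\newcommand{\nb}{\nabla}
\newcommand{\pr}{\partial}
\newcommand{\Lm}{\Lambda}
\newcommand{\Gm}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ry}{\mathsf R}
\newcommand{\bb}{\mathbf b}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\allowdisplaybreaks

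\begin{document}
\title[Blow-up for the corotational Oldroyd-B model]{Finite time blow-up for the two-dimensional corotational Oldroyd-B model with Dini continuous data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the viscous corotational Oldroyd-B model in the plane, without stress diffusion or external force. For all Reynolds and Weissenberg numbers and every coupling parameter $\omega\in(0,1)$, we construct a strong solution of finite energy which starts from rest and whose stress becomes unbounded in finite time. The initial stress is Dini continuous, belongs to $H^1$, and is smooth away from one point. The problem is locally uniquely solvable for such data, so the singularity is a breakdown at a positive time. In particular, smooth solutions obey no a priori bound in terms of these norms of the data.
\end{abstract}
\maketitle

\section{Introduction}
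\noindent The Oldroyd-B equations \cite{O} describe an incompressible fluid whose stress has a Newtonian part and an elastic part $\tau$. In dimensionless variables they read
\begin{equation}\label{OB}
\begin{cases}
\mathrm{Re}\,(u_t+u\cdot\nb u)-(1-\omega)\Delta u+\nb\Pi=\dv\tau,\qquad \dv u=0,\\
\mathrm{We}\,\big(\tau_t+u\cdot\nb\tau+\tau W-W\tau-\alpha(D\tau+\tau D)\big)+\tau=2\omega D .
\end{cases}
\end{equation}
Here $u$ is the velocity, $\Pi$ is the pressure and $\tau$ is a symmetric matrix. The matrices $D=D(u)$ and $W=W(u)$ are the symmetric and skew parts of $\nb u=(\pr_ju_i)_{ij}$. The parameters are $\mathrm{Re},\mathrm{We}>0$, $\omega\in(0,1)$ and $\alpha\in[-1,1]$. This paper concerns the \emph{corotational} model $\alpha=0$ on $\R^2$. It is the case with the best a priori estimates, because the flow rotates the stress and does not stretch it.

Earlier work on \eqref{OB} may be sorted by the size of the data.

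\noindent{\bf (I) {\em Small} or partially small data.}
Guillop\'e and Saut \cite{GS} obtained local strong solutions, and global ones for small data and small $\omega$. Chemin and Masmoudi \cite{CM} developed the theory in critical Besov spaces, where Zi, Fang and Zhang \cite{ZFZ} later removed the restriction on $\omega$. Fang and Zi \cite{FZ} allowed one component $u^d_0$ of the initial velocity to be large, provided that the other components, $\omega u_0^d$ and $\tau_0$ are small.

\noindent{\bf (II) {\em Large} data.}
For $\alpha=0$, Lions and Masmoudi \cite{LM} constructed global weak solutions. In the plane these propagate $L^q$ bounds on $\tau$ for every finite $q\ge2$. Whether strong solutions are global is a well-known problem, see \cite{ER,YX}, and the answer is positive for several neighbouring planar systems. Constantin and Kliegl \cite{CK} proved this with stress diffusion. For $\alpha=0$, Ye and Xu \cite{YX} showed that it suffices to add any positive power of $-\Delta$ to the stress equation, or to replace $-\Delta u$ by any higher power. De Anna and Paicu \cite{DP} obtained large global solutions when the coupling term $2\omega D$ is absent. When it is present, they bound the lifespan from below in terms of the $L^2\cap\dot B^0_{\infty,1}$ norm of the stress. The known negative results concern short times and spaces outside the well-posedness theory: see Elgindi and Masmoudi \cite{EM} for $L^\infty$, and Li, Yu and Zhu \cite{LYZ} for Besov spaces.

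Our starting point is the question, left by \cite{FZ}, of what happens when the initial stress is large. We show that strong solutions can then blow up, even in the planar corotational model and for every $\omega\in(0,1)$. To our knowledge, no finite time singularity was known for this model.

The difficulty is that, along trajectories, $|\tau|$ increases at a rate at most $C|D|$, while at small scales $D$ is essentially a singular integral of $\tau$. Each dyadic scale thus contributes $O(\|\tau\|_{L^\infty})$ to $D$, and a bounded number of scales can only produce exponential growth. A singularity requires an unbounded number of scales to act at the same time. The construction has three ingredients.

\begin{itemize}
\item At a symmetric stagnation point, let $L(t)$ be the time integral of the strain rate. A small wave packet placed in the initial stress, at a much finer scale than the rest of the solution, changes $L$ by an amount computed from an ODE. Many nested packets produce a continuous deformation $L(\rho,t)$, where $\rho$ labels the scale. Approximately,
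\[
\pr_\rho\pr_tL=-q\,U'(L-\ell),\qquad U(y)=\tfrac14(1-\operatorname{sech}2y).
\]
Here $q(\rho,t)$ is the amplitude of the packet, and $\ell(\rho)$ is a control which fixes its initial aspect ratio.
\item This is a wave equation in characteristic coordinates, with a potential well at $\ell$. Its two energy identities allow us to trap $L$ in the well on a short time interval, and then to drag it very far. The stress follows $L$.
\item While the stress is large, the packets able to drag it towards the opposite sign grow exponentially, so they may be tiny initially. This gives infinitely many reversals of increasing size in finite time.
\end{itemize}

Several ideas come from work on the Euler equations. Waves on an affine flow go back to Kelvin and to Craik and Criminale \cite{CC}. The accumulation of strain over many scales at a symmetric point was used by Kiselev and \v Sver\'ak \cite{KS} and by Bourgain and Li \cite{BL}. A reduced equation in the variables time and scale is the basis of Elgindi's blow-up \cite{E}. Singularities made of infinitely many layers are due to C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. Cascades of amplified waves underlie the recent smooth Euler singularities of OpenAI (see the exposition \cite{Z}) and of Alp\"oge, Buckmaster and Coiculescu \cite{ABC}. What is specific to the present problem is the control of a whole continuum of waves at each stage.

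\begin{defn}
Let $X$ be the space of bounded continuous functions in $H^1(\R^2)$, with norm $\|f\|_{L^\infty}+\|f\|_{H^1}$. A \emph{strong solution} on $[0,T]$ is a solution $(u,\tau)\in C([0,T];L^2)$ with
\[
\cN_T(u,\tau):=\|\nb u\|_{L^2(0,T;X)}+\|\tau\|_{L^\infty(0,T;X)}<\infty .
\]
The space $\cD$ of Dini continuous elements of $X$ carries the norm
\[
\|f\|_{\cD}:=\|f\|_X+\int_0^1\sup_{|x-x'|\le h}|f(x)-f(x')|\,\frac{dh}h .
\]
\end{defn}

Every divergence free $u_0\in H^2$ and every symmetric $\tau_0\in\cD$ generate a unique local strong solution, see Proposition \ref{LWP}. The main result is the following.

\begin{thm}\label{main}
Let $\alpha=0$, $\mathrm{Re},\mathrm{We}>0$, $\omega\in(0,1)$ and $\epsilon_0>0$. There exist $T_*\in(0,\epsilon_0)$ and a symmetric tensor $\tau_0\in\cD$ such that the strong solution of \eqref{OB} on $\R^2$ with data $(0,\tau_0)$ exists on $[0,T]$ for every $T<T_*$, and
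\begin{gather*}
\limsup_{t\uparrow T_*}\,(\tau_{11}-\tau_{22})(t,0)=+\infty,\qquad
\liminf_{t\uparrow T_*}\,(\tau_{11}-\tau_{22})(t,0)=-\infty,\\
\int_0^{T_*}|\nb u(t,0)|\,dt=\infty .
\end{gather*}
The tensor $\tau_0$ is smooth on $\R^2\setminus\{0\}$ and belongs to $B^1_{2,q}$ for every $q>1$. Moreover, $\|\tau_0-\tau^\flat\|_{\cD}<\epsilon_0$ for some $\tau^\flat\in C_c^\infty$ such that $(0,e^{-t/\mathrm{We}}\tau^\flat)$ is a global solution.
\end{thm}

\begin{coro}\label{cor}
There are smooth solutions $(u^k,\tau^k)$ on $[0,T_*]$ such that $u^k(0)=0$, the tensors $\tau^k(0)$ are Schwartz functions converging in $\cD$, and $\|\tau^k\|_{L^\infty((0,T_*)\times\R^2)}\to\infty$.
\end{coro}

\begin{rem}
The planar Euler equations have global solutions for Dini continuous vorticity \cite{BdV}. Theorem \ref{main} shows that the analogous statement for \eqref{OB} is false. It does not settle the problem for smooth or H\"older continuous data, nor for the endpoint $q=1$ used in \cite{FZ}. By Corollary \ref{cor}, however, global regularity for those data cannot come from an a priori bound that depends only on the energy and on the $H^1$, $B^0_{\infty,1}$ and Dini norms of $\tau_0$.
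\end{rem}

Section 2 contains the product and stability estimates and the local theory. In Section 3 we carry out one reversal of the stress, first for the reduced equation and then for \eqref{OB}. Section 4 iterates this step.

\bigbreak\noindent{\bf Notation.}
\begin{enumerate}
\item We write $[\tau,W]=\tau W-W\tau$. After dividing $\tau$ and $\Pi$ by $1-\omega$, the system becomes
\begin{equation}\label{sys}
\begin{cases}
\Ry(u_t+u\cdot\nb u)-\Delta u+\nb\Pi=\dv\tau,\qquad\dv u=0,\\
\tau_t+u\cdot\nb\tau+[\tau,W(u)]+\lambda\tau=2\kappa D(u),
\end{cases}
\end{equation}
with $\Ry=\frac{\mathrm{Re}}{1-\omega}$, $\lambda=\frac1{\mathrm{We}}$ and $\kappa=\frac{\omega}{(1-\omega)\mathrm{We}}$. We work with \eqref{sys} from now on.
\item The constants $C$, and those implied by $\les$, $\approx$ and $O(\cdot)$, depend only on $\Ry,\lambda,\kappa$.
\item A \emph{smooth solution} is one that is continuous in time with values in every $H^k(\R^2)$.
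\end{enumerate}

\section{Functional Tools}
\noindent We measure errors in the Hilbert space $Y:=\dot H^{-1/2}\cap\dot H^2$, for which $L^{4/3}\cap H^2\hookrightarrow Y\hookrightarrow H^2$. Put $\|g\|_*:=\|g\|_{L^\infty}+\|\nb g\|_{H^1}$, so that $\|g\|_*\les\|g\|_Y$.

\begin{lem}\label{prod}
Let $\dv V=0$ and $w\in L^2$. Then
\begin{gather*}
\|g\zeta\|_{\dot H^{-1/2}}\les(\|g\|_{L^\infty}+\|\nb g\|_{L^2})\|\zeta\|_{\dot H^{-1/2}},\qquad
\|w\cdot\nb g\|_{\dot H^{-1/2}}\les\|\nb g\|_{L^2}\|\nb w\|_{\dot H^{-1/2}},\\
|(V\cdot\nb\zeta\,|\,\zeta)_{\dot H^{-1/2}}|\les\|\nb V\|_{L^\infty}\|\zeta\|_{\dot H^{-1/2}}^2,\\
\|g\zeta\|_Y\les\|g\|_*\|\zeta\|_Y,\quad
\|w\cdot\nb g\|_Y\les\|\nb g\|_{H^2}\|\nb w\|_Y,\quad
|(V\cdot\nb\zeta\,|\,\zeta)_Y|\les\|\nb V\|_*\|\zeta\|_Y^2 .
\end{gather*}
\end{lem}
\begin{proof}
The first bound is dual to the fractional Leibniz rule in $\dot H^{1/2}$, combined with $\dot H^{1/2}\hookrightarrow L^4$. The second follows from this embedding and its dual. For the third, composition with the time $t$ flow of $V$ has norm $1$ on $L^2$ and at most $e^{|t|\|\nb V\|_{L^\infty}}$ on $\dot H^{-1}$. Interpolate, and differentiate at $t=0$. The $\dot H^2$ parts of the last three bounds follow from the Leibniz rule, the embeddings $H^1\hookrightarrow L^4$ and $H^2\hookrightarrow L^\infty$, and $\|w\|_{L^\infty}\les\|w\|_{\dot H^{1/2}}+\|w\|_{\dot H^3}$.
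\end{proof}

Data in $\bigcap_kH^k$ generate a unique local smooth solution \cite{CM}. For $k\ge3$, the Moser product and commutator inequalities show that $E_k:=\Ry\|u\|_{H^k}^2+\|\tau\|_{H^k}^2$ obeys
\begin{equation}\label{tame}
E_k'+\|\nb u\|_{H^k}^2\le C_k\big(1+\|\nb u\|_{L^\infty}+\|\tau\|_{L^\infty}^2\big)E_k .
\end{equation}
In particular, a smooth solution continues as long as $\cN_T$ stays bounded.

\begin{lem}\label{stab}
Let $(V,\Theta)$ be smooth and satisfy \eqref{sys} with additional terms $f_1$ and $f_2$ on the right of the momentum and stress equations. Let $(V+w,\Theta+\zeta)$ be a smooth solution of \eqref{sys}. Then $E:=\Ry\|w\|_Y^2+\|\zeta\|_Y^2$ satisfies
\[
E'+\|\nb w\|_Y^2\le C\big(1+\|\nb V\|_*+\|\Theta\|_{L^\infty}^2+\|\nb\Theta\|_{H^2}^2+E\big)E+\Ry^{-1}\|f_1\|_Y^2+\|f_2\|_Y^2 ,
\]
with $C$ independent of $\Ry$.
\end{lem}
\begin{proof}
The differences solve
\begin{gather*}
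\Ry\big(w_t+(V+w)\cdot\nb w+w\cdot\nb V\big)-\Delta w+\nb\pi=\dv\zeta-f_1,\\
\zeta_t+(V+w)\cdot\nb\zeta+w\cdot\nb\Theta+[\zeta,W(V+w)]+[\Theta,W(w)]+\lambda\zeta=2\kappa D(w)-f_2 .
\end{gather*}
All products here lie in $L^{4/3}$, so membership in $Y$ is propagated. Take the scalar products in $Y$ with $w$ and $\zeta$. By Lemma \ref{prod}, the terms other than the dissipation and the sources are bounded by
\[
C\big(\|\nb V\|_*+\|\nb w\|_Y\big)E+C\big(1+\|\Theta\|_{L^\infty}+\|\nb\Theta\|_{H^2}\big)\|\nb w\|_Y\|\zeta\|_Y .
\]
Young's inequality concludes the proof.
\end{proof}

The space $X_0:=H^1\cap B^0_{\infty,1}$ was used in \cite{DLY} for a model with stress diffusion. It is contained in $X$, and it contains both $B^1_{2,1}$ and $\cD$.

\begin{prop}\label{LWP}
Strong solutions are uniquely determined by their data. If $u_0\in H^2$, $\dv u_0=0$ and $\tau_0\in X_0$, a strong solution exists on some interval $[0,T]$.
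\end{prop}
\begin{proof}
The difference of two strong solutions with the same data lies in $W^{1,1}(0,T;\dot H^{-1/2})$. Repeat the proof of Lemma \ref{stab} in $\dot H^{-1/2}$, using the first three bounds of Lemma \ref{prod}. The corresponding energy obeys
\begin{equation}\label{uniq}
E'\les\big(1+\|\nb u^{(1)}\|_X+\|\nb u^{(2)}\|_X+\|\tau^{(1)}\|_X^2\big)E ,
\end{equation}
which gives uniqueness.

The space $X_0$ is an algebra. Indeed, $X$ is one, the paraproducts map $L^\infty\times B^0_{\infty,1}$ to $B^0_{\infty,1}$, and the remainder maps $H^1\times H^1$ to $B^2_{1,1}\hookrightarrow B^0_{\infty,1}$. For a smooth solution and $T\le1$, set
\[
A_u=\|u\|_{L^4_TH^{3/2}}+\|\nb u\|_{L^2_TX_0},\qquad A_\tau=\|\tau\|_{L^\infty_TH^1}+\|\tau\|_{\tilde L^\infty_TB^0_{\infty,1}},
\]
where the last norm is the Chemin--Lerner norm. We use the heat and transport estimates of \cite[Chapters 2 and 3]{BCD}, treat the lowest frequency block of $u$ in $L^2$, and note that $H^{3/2}$ is an algebra contained in $X_0$. This gives
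\[
A_u\les T^{1/4}\|u_0\|_{H^2}+T^{1/2}A_\tau+A_u^2,\qquad
A_\tau\les e^{CT^{1/2}A_u}\big(\|\tau_0\|_{X_0}+T^{1/2}A_u(1+A_\tau)\big).
\]
Hence the solutions with frequency-truncated data exist and are uniformly bounded on a common interval. Their differences tend to zero in $C_T\dot H^{-1/2}$ by \eqref{uniq}. They are also bounded in $L^\infty_TH^1$, so they converge in $C_TL^2$, and the limit is a strong solution.
\end{proof}

\section{{\em A Priori} Estimates for One Reversal of the Stress}
\noindent We call $(u,\tau)$ \emph{symmetric} if $u(Ox)=Ou(x)$ and $\tau(Ox)=O\tau(x)O$ for both reflections $O$ in the coordinate axes. This property is preserved by \eqref{sys}. For such solutions $u(t,0)=0$, $\nb u(t,0)=A(t)=\diag(a(t),-a(t))$, and $\tau(t,0)$ is diagonal. We call $a$ the \emph{strain} of the solution. The function $M:=\frac12(\tau_{11}-\tau_{22})(t,0)$ satisfies
\begin{equation}\label{Meq}
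M'+\lambda M=2\kappa a,\qquad M(0)=M_0 .
\end{equation}
The number $M_0$ stays fixed throughout the construction. For any $a\in L^2(0,T)$ with $T\le1$, we define $M$ by \eqref{Meq} and put $L(t):=\int_0^ta$.

Without inertia, the linearization of \eqref{sys} at $(Ax,\tau(t,0))$ is
\begin{equation}\label{lin}
-\Delta v+\nb\pi=\dv\sigma,\quad\dv v=0,\quad
\sigma_t+Ax\cdot\nb\sigma+[\diag(M,-M),W(v)]+\lambda\sigma=2\kappa D(v).
\end{equation}
Given $\ell\in\R$ and a function $\bb(t)=(p(t),q(t))$, set
\[
y=L-\ell,\qquad c=\tanh2y,\qquad s=\operatorname{sech}2y,\qquad\beta=cq-sp .
\]
The functions $\mathsf C=\cos(e^{-y}x_1)\cos(e^yx_2)$ and $\mathsf S=\sin(e^{-y}x_1)\sin(e^yx_2)$ are transported by $Ax$. Consider
\begin{equation}\label{mode}
\sigma=\begin{pmatrix}p\,\mathsf C&q\,\mathsf S\\ q\,\mathsf S&-p\,\mathsf C\end{pmatrix},\qquad
v=(\pr_2\psi,-\pr_1\psi),\qquad\psi=\tfrac12s\beta\,\mathsf S .
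\end{equation}
We have $\Delta\mathsf S=-\frac2s\mathsf S$ and $(\pr_2^2-\pr_1^2)\mathsf S=-\frac{2c}s\mathsf S$. Thus $-\Delta^2\psi=2\pr_1\pr_2\sigma_{11}+(\pr_2^2-\pr_1^2)\sigma_{12}$, which is the Stokes equation in \eqref{lin}. Moreover
\[
D_{11}(v)=\tfrac12s\beta\,\mathsf C,\qquad D_{12}(v)=-\tfrac12c\beta\,\mathsf S,\qquad W_{12}(v)=-\tfrac12\beta\,\mathsf S .
\]
Therefore $|\sigma|+|\nb v|\les|\bb|$, and \eqref{mode} solves \eqref{lin} provided that
\begin{equation}\label{ode}
p'+\lambda p=\kappa s\beta,\qquad q'+\lambda q=(M-\kappa c)\beta .
\end{equation}
For the solution of \eqref{ode} with $\bb(0)=\bb_0$, we denote the strain of $v$ by
\[
\cK(a,\ell,\bb_0):=\tfrac12s\beta .
\]
A \emph{path of length $m$} is a continuous, piecewise $C^1$ map $a:[0,m]\to L^2(0,T)$ such that
\begin{equation}\label{path}
\pr_\rho a=\cK\big(a(\rho),\ell(\rho),\bb_0(\rho)\big)
\end{equation}
for some piecewise continuous controls $\ell$ and $\bb_0=(p_0,q_0)$.

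\begin{defn}\label{plateau}
Let $\Lm$ be large, $G:=(\log\Lm)^2$ and $t_0:=T-G/\Lm\ge0$. We say that $a\in L^2(0,T)$ has a \emph{plateau} $J=[t_0,T]$ of size $\Lm$ and sign $\pm$ if
\[
\Lm\le\pm M\le2\Lm\ \text{ on }J,\qquad\osc_JL\le\tfrac1{100},\qquad\int_0^{t_0}|M|\,dt\le10^{-5}G,\qquad\|a\|_{L^2}+|M_0|\le\Lm^6 .
\]
\end{defn}

In this section $\Lm$ is larger than a threshold depending only on $\Ry,\lambda,\kappa$, and $o(1)$ refers to $\Lm\to\infty$. We put
\[
\Gm:=\Lm^{1000},\qquad\nu:=\log\Gm,\qquad\Xi:=e^{G/1000}.
\]
Thus $\nu^2=10^6G$. Every fixed power of $\nu$ is $o(\Lm^{1/2})$, and every fixed power of $\Gm$ is $o(\Xi)$.

\begin{prop}\label{P1}
Let $a$ have a plateau $[t_0,T]$ of size $\Lm$. There are $t_0<t_0^+<T^+\le T$ and a path in $L^2(0,T^+)$ of length $m\les\Gm^{5.4}$, starting from $a$, with $\|a(\rho)\|_{L^2}+|\ell(\rho)|\le\Gm^6$ and with the following properties.
\begin{enumerate}
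\item[(i)] Every $\tilde a$ with $\|\tilde a-a(m)\|_{L^2}\le\Xi^{-1}$ has a plateau $[t_0^+,T^+]$ of size $\Gm$ and of the opposite sign.
\item[(ii)] Let $\delta:=\|\tilde a-a(\rho)\|_{L^2}+|\tilde\ell-\ell(\rho)|\le\Xi^{-1}$, and let $\tilde\bb$ solve \eqref{ode} for $(\tilde a,\tilde\ell)$ with $\tilde\bb(0)=\bb_0(\rho)$. Then $|\tilde\bb|\le C$ on $[0,T^+]$, $|\tilde\bb|\le e^{-G/4}$ on $[0,t_0]$, and
\[
\|\cK(\tilde a,\tilde\ell,\bb_0(\rho))-\pr_\rho a(\rho)\|_{L^\infty(0,T^+)}\le\Xi\delta .
\]
\end{enumerate}
\end{prop}

We first record how a mode grows on a short interval.

\begin{lem}\label{growth}
Let $J'=[t_0,T_1]\subset J$. Assume that the coefficients of \eqref{ode} satisfy $\int_{J'}|M|\le\nu^4$ and $\int_{J'}(Mc)_-\le4$. Then the solution with $(p,q)(t_0)=(0,\gamma)$, $\gamma>0$, satisfies on $J'$
\[
q(t)=(1+o(1))\,\gamma\exp\int_{t_0}^tMc,\qquad|p|\le\Lm^{-1/2}q .
\]
Any solution $\hat\bb$ of \eqref{ode} satisfies $|\hat\bb(t)|\les\nu^4\frac{q(t)}{q(t')}|\hat\bb(t')|$ for $t'\le t$ in $J'$.
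\end{lem}
\begin{proof}
Write \eqref{ode} as
\begin{equation}\label{ode2}
p'+(\lambda+\kappa s^2)p=\kappa scq,\qquad q'+(\lambda+\kappa c^2-Mc)q=-(M-\kappa c)sp .
\end{equation}
As long as $|p|\le\Lm^{-1/2}q$, we have $(\log q)'=Mc+O(1+|M|\Lm^{-1/2})$. This gives the formula for $q$, and $q(t')\les q(t)$ for $t'\le t$. The first equation then yields $|p|\les|J|q=o(\Lm^{-1/2})q$, so the assumption persists.

Let $P$ and $Q$ be the suprema over $[t',t]$ of $|\hat p|$ and $|\hat q|$ divided by $\exp\int_{t'}^{\,\cdot}(Mc)_+$. By \eqref{ode2}, $P\le|\hat p(t')|+C|J|Q$ and $Q\le|\hat q(t')|+C\nu^4P$. Since $\nu^4|J|=o(1)$, the last claim follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
The substitution $(a,M_0,\ell,p,q)\to(-a,-M_0,-\ell,-p,q)$ preserves \eqref{ode} and \eqref{path}. We may therefore assume that the plateau is negative. Let $M^0$ denote the function $M$ at the start of the path.

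The controls are chosen by feedback. In each step we prescribe $\ell$ and a reference time $t_*\in J$. From now on, $(p,q)$ is the solution of \eqref{ode} with
\[
(p,q)(t_0)=(0,\gamma),\qquad\text{where $\gamma$ is fixed by }q(t_*)=1,
\]
and we take $\bb_0=-(p,q)(0)$. Put $U(y)=\frac14(1-s)$. Then $U'=\frac12sc$, $U\approx c^2$ and $|U'|\les U^{1/2}$. By \eqref{ode}, \eqref{path} and \eqref{ode2},
\begin{equation}\label{red}
y_{t\rho}=a_\rho=-qU'(y)+\tfrac12s^2p,\qquad p_t+\lambda p=-2\kappa y_{t\rho},\qquad|p(t)|\les\int_{t_0}^t|qU'(y)|\quad(t\ge t_0).
\end{equation}
This is an ODE for $a(\rho)\in L^2$, locally Lipschitz as long as $q(t_*)/q(t_0)>0$. All estimates below are proved by continuity in $\rho$. They keep $a_\rho$ bounded and this ratio at least $1$, so they also give existence on the stated intervals.

In every step we shall have $\gamma\le e^{-G/3}$, and the total length will be less than $\Gm^6$. This disposes of the interval $[0,t_0]$. Indeed, while $|M-M^0|\le1$ there, the propagator of \eqref{ode} between any two times in $[0,t_0]$ is $O(e^{10^{-5}G})$. Hence $|a_\rho|\le e^{-G/4}$ on $[0,t_0]$, and $a$, $L$, $M$ change there by $o(1)$ along the whole path.

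\medskip\noindent{\em Step 1: creating a record time.}
Let $t_*=T':=T-1/\Lm$ and $\ell=L(\rho,t_0)+2$. Set $h(\rho,t):=\int_{t_0}^t(a(\rho)-a(0))$. Assume that $-\frac1{100}\le h\le1$ on $[t_0,T']$, and that $|M-M^0|\le\Lm/100$ on $J$. On $[t_0,T']$ we then have $-3\le y\le-0.99$ and $\Lm/2\le Mc\le3\Lm$. Lemma \ref{growth} applies on $J$. It gives $\gamma\le e^{-G/3}$, $|a_\rho|\les1$ on $J$, and
\[
a_\rho\approx q,\qquad e^{-3\Lm(T'-t)}\les q\les e^{-\Lm(T'-t)/2}\qquad\text{on }[t_0,T'].
\]
So on $[t_0,T']$ the function $h$ increases in both variables, $h_\rho(T')\approx\Lm^{-1}$, and $h_\rho(t)\les\Lm^{-1}e^{-\Lm(T'-t)/2}$. We stop when $h(T')=1$, after a length comparable to $\Lm$. Up to then $L$ and $M$ change by $O(1)$ on $J$, so the assumptions persist.

At the end, there is a constant $C_1\ge1$ such that $h\le\frac1{10}$ for $t\le T'':=T'-C_1/\Lm$. Let $B:=\Lm/(10C_1)$, and let $t_1$ maximize $L(t)-Bt$ on $[T'',T']$. Then $L(t_1)-L(t_0)\ge0.89$, while $L(t)-L(t_0)\le0.11$ on $[t_0,T'']$. Consequently
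\begin{equation}\label{cone}
\min\{B(t_1-t),\tfrac12\}\le z_0(t):=L(t_1)-L(t)\le2\quad\text{on }[t_0,t_1],\qquad\|a\|_{L^2}\le2\Lm^6 .
\end{equation}
Now set
\[
\theta:=\frac{\nu^2+\nu}\Gm,\qquad T^+:=t_1+\theta\le T,\qquad t_0^+:=t_1+\frac\nu\Gm,\qquad I:=[t_1,T^+].
\]
We restrict everything to $[0,T^+]$ and reset $\rho$ to $0$. For the rest of the path we take
\[
t_*=t_1,\qquad\ell(\rho)=L(\rho,t_1)+g(\rho),
\]
where $g$ is a nondecreasing Lipschitz function with $g(0)=0$, specified below. Thus $y(\rho,t_1)=-g(\rho)$, and the evolution on $[0,t_1]$ is independent of that on $I$.

\medskip\noindent{\em Step 2: the interval $[t_0,t_1]$.}
We claim that for any such $g$ and $0\le\rho\le\Gm^6$,
\begin{equation}\label{past}
S(\rho):=\int_{t_0}^{t_1}s\,dt\les\frac{\nu^5}{1+\rho}.
\end{equation}
Write $z=-y$ and $d=t_1-t$, and assume that on $[t_0,t_1]$
\begin{equation}\label{boot}
z-g\ge\tfrac12z_0,\qquad|M-M^0|\le\tfrac{\Lm}{100},\qquad\int_0^\rho S\le\nu^7 .
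\end{equation}
The quotient $(z-g)/z_0$ is continuous in $\rho$ uniformly in $t$, because $z_0\gtrsim d$ and $a_\rho$ is bounded. So it suffices to improve \eqref{boot}.

We have $Mc\ge0$, and $Mc\ge0.45\Lm$ for $d\ge5C_1/\Lm$. Lemma \ref{growth} and \eqref{red} give
\[
\gamma\le e^{-G/3},\qquad0<q\les1,\qquad|p|\les S,\qquad|a_\rho|\les s,\qquad q\gtrsim1\ \text{ for }d\le1/\Lm .
\]
Since $U'$ is odd, \eqref{red} also gives
\[
z=\tilde z+O(\nu^7d),\qquad\tilde z:=z_0+g+\int_0^\rho\!\!\int_t^{t_1}qU'(z).
\]
By \eqref{cone} and $d\le G/\Lm$, we have $\nu^7d=o(z_0)$. This improves the first bound in \eqref{boot}. It also shows that $z=(1+o(1))\tilde z$ and $z=\tilde z+o(1)$. Note that $\tilde z-z_0$ is nondecreasing in both $\rho$ and $d$.

Fix $\rho$ and $d$ with $1/\rho\le d\le1/\Lm$, and let $R:=\tilde z(\rho,d)+3$. On the rectangle $\rho'\le\rho$, $d'\le d$ we have $0\le z\le R$. Hence $qU'(z)\ge k_0\tilde z$ there, with $k_0\approx e^{-2R}/R$. Therefore
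\[
\tilde z(\rho',d')\ge d'+k_0\int_0^{\rho'}\!\!\int_0^{d'}\tilde z .
\]
Iterating this inequality, we find
\[
R\ge d\sum_{j\ge0}\frac{(k_0\rho d)^j}{j!\,(j+1)!}\ge\frac1\rho\cosh\sqrt{k_0\rho d}.
\]
If $R\le3\nu$, this gives $k_0\rho d\les\nu^2$, so that $e^{-2R}\les\nu^3/(\rho d)$. If $R>3\nu$, then $e^{-2R}\le\Gm^{-6}\le1/\rho$. Since $s\les e^{-2R}$, we obtain
\[
s\les\frac{\nu^3}{1+\rho d}\qquad\text{for }d\le1/\Lm,
\]
the case $\rho d\le1$ being trivial. For $d\ge1/\Lm$ we have $\tilde z(\rho,d)\ge\tilde z(\rho,1/\Lm)-2$, so $s\les\nu^3\Lm/\rho$. Integration over $d\le G/\Lm$, together with $S\le1$, gives \eqref{past}. It follows that $\int_0^\rho S\les\nu^6$, and that $L$ and $M$ change by $O(\nu^6)$ on $[t_0,t_1]$. This improves the rest of \eqref{boot}.

\medskip\noindent{\em Step 3: trapping $L$ in the well on $I$.}
In this step and the next we assume, and then improve, the bounds
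\begin{equation}\label{bootI}
|M|\le\nu\Gm\ \text{ on }I,\qquad\nu\Gm\int_I\sup_\rho|c|\,dt\le1 .
\end{equation}
The supremum runs over the part of the current step that has been constructed. Under \eqref{bootI}, Lemma \ref{growth} applies on $[t_0,T^+]$, and on $I$ we have
\begin{equation}\label{qt}
q\approx1,\qquad|q_t|\les\nu\Gm\big(|c|+\Lm^{-1/2}\big).
\end{equation}
In particular, if the second quantity in \eqref{bootI} is $o(1)$, then so is $\int_I\sup_\rho|q_t|\,dt$. An integration by parts in \eqref{Meq} gives
\begin{equation}\label{MI}
M=2\kappa(y+g)+O\big(\Lm+\theta\sup\nolimits_I|y+g|\big)\qquad\text{on }I.
\end{equation}
Multiplying the first equation of \eqref{red} by $y_t$ and by $y_\rho/q$, we get the two identities
\begin{align}
\pr_\rho\frac{y_t^2}2+\pr_t(qU)&=q_tU+\frac{s^2}2p\,y_t,\label{id1}\\
\pr_t\frac{y_\rho^2}{2q}+\pr_\rho U&=-\frac{q_t}{2q^2}y_\rho^2+\frac{s^2}{2q}p\,y_\rho .\label{id2}
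\end{align}

First take $g=0$ and $\rho\le2\rho_*$, where $\rho_*:=\Gm^{5/2}$. Let
\[
\cE:=\sup_{\rho'\le\rho}\int_Iy_t^2\,dt+\sup_{t\in I}\int_0^\rho U\,d\rho',
\]
and assume that $\cE\le\Gm^{1/2}$. Since $y(\rho,t_1)=0$, we have $|y|\le(\theta\cE)^{1/2}\les\nu\Gm^{-1/4}$ on $I$. With \eqref{MI}, this improves \eqref{bootI} and gives $\int_I\sup_\rho|q_t|=o(1)$. By \eqref{red} and \eqref{past},
\[
\int_0^\rho\sup_I|p|\,d\rho'\les\int_0^\rho\Big(S+\int_IU^{1/2}dt\Big)d\rho'\les\nu^6+\theta(\rho_*\cE)^{1/2}.
\]
Integrate \eqref{id1} over the rectangles $[0,\rho']\times[t_1,t]$. There is no boundary term at $t_1$, and so
\[
\cE\les\Lm^{12}+o(1)\cE+(\theta\cE)^{1/2}\big(\nu^6+\theta(\rho_*\cE)^{1/2}\big)\les\Lm^{12}+o(1)\cE .
\]
Thus $\cE\les\Lm^{12}=\Gm^{0.012}$ up to $\rho=2\rho_*$. By averaging, there is $\rho_1\in[\rho_*,2\rho_*]$ with
\begin{equation}\label{flat}
\int_IU(y(\rho_1,t))\,dt\le C\theta\Lm^{12}/\rho_*\le\mu:=\Gm^{-3.4}.
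\end{equation}
We stop this step at $\rho_1$.

\medskip\noindent{\em Step 4: dragging the well.}
Now take
\[
g(\rho)=\frac\mu\Gm(\rho-\rho_1)\qquad\text{for }\rho_1\le\rho\le\rho_1+m_1,\qquad m_1:=\frac{3\Gm^2}{4\kappa\mu}\approx\Gm^{5.4}.
\]
Then $\int(g')^2d\rho\approx\mu$, and $2\kappa g=\frac32\Gm$ at the end. Let
\[
\cF:=\sup_{\rho_1\le\rho'\le\rho}\int_IU\,dt+\sup_{t\in I}\int_{\rho_1}^\rho y_\rho^2\,d\rho',
\]
and assume that $\cF\le\nu\mu$. We have
\begin{equation}\label{ysup}
|y|\le1+(m_1\cF)^{1/2}\les1+\Gm(\cF/\mu)^{1/2},
\end{equation}
so \eqref{MI} improves the first bound in \eqref{bootI}. Since $|\pr_\rho U|\les U^{1/2}|y_\rho|$, the Cauchy--Schwarz inequality gives
\[
\int_I\sup_\rho U\,dt\les\mu+(\theta m_1)^{1/2}\cF\les\nu^2\Gm^{-1.2}.
\]
Hence
\[
\nu\Gm\int_I\sup_\rho|c|\,dt\les\nu\Gm\theta^{1/2}\cdot\nu\Gm^{-0.6}\les\nu^3\Gm^{-0.1}.
\]
This improves the second bound in \eqref{bootI}, and again $\int_I\sup_\rho|q_t|=o(1)$.

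Integrate the second equation of \eqref{red} from $t_1$, where $|p|\les S$ and $y_\rho=-g'$. This gives $|p|\les S+g'+|y_\rho|+\int_I|y_\rho|\,dt$ on $I$. By \eqref{past} and $\rho_1\ge\rho_*$,
\begin{equation}\label{p2}
\sup_{t\in I}\int_{\rho_1}^\rho p^2\,d\rho'\les\nu^{10}\rho_*^{-1}+\mu+\cF\les\nu^{10}\Gm^{-5/2}.
\end{equation}
Now integrate \eqref{id2} over $[\rho_1,\rho']\times[t_1,t]$ and use \eqref{flat}:
\[
\cF\les\mu+o(1)\cF+\theta\nu^5\Gm^{-5/4}\cF^{1/2}\les\mu+o(1)\cF+\nu^8\Gm^{-3.95}.
\]
Therefore $\cF\les\mu$ throughout the step. By \eqref{ysup} and \eqref{MI}, $|y|+|M|\les\Gm$ on $I$. The path ends at $\rho_1+m_1$.

\medskip\noindent{\em Step 5: the new plateau.}
Let $\cW(\rho):=\int_I(t-t_1)y_t^2\,dt$. Multiply \eqref{id1} by $t-t_1$ and integrate over $I$. The boundary term at $T^+$ has a good sign, and $|q+(t-t_1)q_t|\les\nu^3$ by \eqref{qt}. During Step 4 we thus have
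\[
\cW'\les\nu^3\mu+(\theta\cW)^{1/2}\|p\|_{L^2(I)} .
\]
Since $\cW(\rho_1)\le1$, \eqref{p2} yields
\[
\sup\cW\les1+\nu^3\mu m_1+\theta^2m_1\nu^{10}\Gm^{-5/2}\les\nu^3\Gm^2 .
\]
Let $J^+=[t_0^+,T^+]$, an interval of length $\nu^2/\Gm$ on which $t-t_1\ge\nu/\Gm$. At the end of the path $\int_{J^+}y_t^2\les\nu^2\Gm^3$, and hence
\[
\sup_{J^+}U\le\frac1{|J^+|}\int_{J^+}U+\int_{J^+}|U'y_t|\les\Gm\mu+(\mu\nu^2\Gm^3)^{1/2}=o(1).
\]
So $y=o(1)$ on $J^+$. This gives $\osc_{J^+}L=o(1)$ and, by \eqref{MI}, $M=(\frac32+o(1))\Gm$ on $J^+$. Moreover
\[
\int_0^{t_0^+}|M|\,dt\le10^{-5}G+1+3G+C\nu\le4G=4\cdot10^{-6}\nu^2 .
\]
The total length, including Step 1, is $m\les\Gm^{5.4}$. Since $|a_\rho|\les1$, we have $\|a(\rho)\|_{L^2}+|\ell(\rho)|\les\Gm^{5.4}$. Thus all conditions of Definition \ref{plateau} hold for $\Gm$, with room to spare. A perturbation of size $\Xi^{-1}$ in $L^2$ changes $L$ and $M$ by $O(\Xi^{-1})$, and (i) follows.

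\medskip\noindent{\em Step 6: stability.}
Fix a point of the path and let $\bb=-(p,q)$. Put $\bar q=\gamma$ on $[0,t_0]$ and $\bar q=q$ on $[t_0,T^+]$, so that $\bar q\les1$. By Lemma \ref{growth} and the bound on $[0,t_0]$, the propagator of \eqref{ode} from $t'$ to $t\ge t'$ is at most $B_1\bar q(t)/\bar q(t')$, where $B_1=C\nu^4e^{10^{-5}G}=C\nu^4\Xi^{1/100}$. Also $|\bb|\le B_1\bar q$ and $|\bb|\les1$.

Since $|M|\les\Gm$ on $[0,T^+]$, the coefficients of \eqref{ode} for $(\tilde a,\tilde\ell)$ and for $(a(\rho),\ell(\rho))$ differ by $O(\Gm\delta)$. Duhamel's formula gives
\[
\sup\frac{|\tilde\bb-\bb|}{\bar q}\les B_1\Gm\delta\,\sup\frac{|\tilde\bb|}{\bar q}.
\]
Hence $|\tilde\bb-\bb|\les B_1^2\Gm\delta\,\bar q$. As $B_1^2\Gm=o(\Xi)$ and $\gamma\le e^{-G/3}$, all the bounds in (ii) follow.
\end{proof}

It remains to realize this path by solutions of \eqref{sys}. We call a smooth symmetric solution on $[0,T]$ \emph{admissible of size $\Lm$} if $u(0)=0$, $\cN_T(u,\tau)\le\Lm^6$, and its strain has a plateau of size $\Lm$.

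\begin{prop}\label{P2}
Let $(u,\tau)$ be admissible of size $\Lm$ with plateau $[t_0,T]$, and let $k\ge1$ be an integer. There is an admissible solution $(u^+,\tau^+)$ of size $\Gm$, with a plateau $[t_0^+,T^+]\subset(t_0,T]$ of the opposite sign, such that $F:=\tau^+(0)-\tau(0)$ is a Schwartz function and
\begin{equation}\label{small}
\cN_{t_0}(u^+-u,\tau^+-\tau)+\|F\|_{\cD}+\|F\|_{B^1_{2,1+1/k}}+\|F\|_{C^k(\{|x|\ge1/k\})}\le\Lm^{-1}.
\end{equation}
\end{prop}
\begin{proof}
Take the path of Proposition \ref{P1}, and set
\[
K=\Gm^6,\qquad\eta=e^{-\Xi^3},\qquad Z=e^{\Xi^5},\qquad\vartheta=e^{-\Xi^6}.
\]
Note that $m\le\Xi$ and $e^{CK^2}\le e^\Xi$. We first choose a small $r_0\le1$ with $\|\tau(0)\|_{H^3}\le r_0^{-2}$, and then a large integer $N$. Put $\eps=m/N\le\vartheta$ and $r_n=\vartheta^nr_0$. Starting from the given solution, we construct smooth symmetric solutions $(u^{[n]},\tau^{[n]})$ on $[0,T^+]$ for $0\le n\le N$. They start from rest, have the same $M_0$, and their strains $a_n$ satisfy
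\begin{equation}\label{ind}
\cN_{T^+}(u^{[n]},\tau^{[n]})\le K,\qquad\|\tau^{[n]}(0)\|_{H^3}\le r_n^{-2},\qquad\delta_n:=\|a_n-a(n\eps)\|_{L^2}\le\frac1{2\Xi}.
\end{equation}
Assume that this has been done up to some $n<N$.

\medskip\noindent{\em Step 1: the wave packet.}
Let $(\sigma^{\ell,\bb_0},v^{\ell,\bb_0})$ be the solution \eqref{mode}, \eqref{ode} of \eqref{lin} for the strain $a_n$. Fix a probability density $\chi\in C_c^\infty(-1,1)$, and define
\[
\mathcal P[\ell,\bb_0](t,x)=\iint\Big(\sigma^{\ell+\eta i,\bb_0}(t,e^jx),\ e^{-j}v^{\ell+\eta i,\bb_0}(t,e^jx)\Big)\chi(i)\chi(j)\,di\,dj .
\]
This is a symmetric solution of \eqref{lin}. With $\rho=n\eps$, set
\[
(\sigma_n,v_n):=\mathcal P[\ell(\rho),\bb_0(\rho)]+\mathcal P[\Xi^4,(-p_0(\rho),0)].
\]
The second packet only serves to make $\sigma_n(0,0)=0$. Its modes have $s\le e^{-\Xi^4}$, and the propagator of \eqref{ode} is at most $e^{CK}$. By \eqref{ode2} they satisfy $|\bb|\le2|p_0(\rho)|$, and their strain is at most $\eta$. Proposition \ref{P1}(ii) applies to the modes of the first packet. Therefore
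\begin{gather}
|\sigma_n|+|\nb v_n|\les1\ \text{ for }t\le T^+,\qquad|\sigma_n|+|\nb v_n|\les e^{-G/4}\ \text{ for }t\le t_0,\label{amp}\\
\|\pr_1(v_n)_1(\cdot,0)-\pr_\rho a(n\eps)\|_{L^\infty}\le\Xi(\delta_n+2\eta).\label{resp}
\end{gather}

The frequencies in each packet are $\xi=(\pm e^{j-y},\pm e^{j+y})$, where $y=\int_0^ta_n-\ell-\eta i$ and $|y|\le\Xi^4+3K$. Change variables from $(i,j)$ to $\xi$. The derivatives of $\bb$ with respect to $\ell$, up to any fixed order, are at most $e^{CK}$. So the Fourier transforms of $\sigma_n$ and $v_n$ are smooth, are supported in
\begin{equation}\label{supp}
e^{-2\Xi^4}\le|\xi|\le e^{2\Xi^4},
\end{equation}
and have derivatives up to any fixed order bounded by $e^{C\Xi^4}$. Thus these functions are bounded in the Schwartz class uniformly in $t,n,N,r_0$, and
\begin{equation}\label{decay}
\langle x\rangle^5|\nb^l(\sigma_n,v_n)|\le Z,\qquad\langle x\rangle^5|\nb^l\pr_tv_n|\le Z(1+|a_n(t)|),\qquad0\le l\le3 .
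\end{equation}

Let $r=r_{n+1}$, and let $(u^{[n+1]},\tau^{[n+1]})$ be the smooth solution with data
\[
\big(0,\ \tau^{[n]}(0)+\eps\sigma_n(0,\cdot/r)\big).
\]
It is symmetric and has the same $M_0$. The second bound in \eqref{ind} holds for $n+1$, because $r_n^{-2}+C\eps Zr^{-2}\le r^{-2}$.

\medskip\noindent{\em Step 2: the error.}
The rescaling $(u,\tau)\mapsto(r^{-1}u(t,rx),\tau(t,rx))$ preserves \eqref{sys}, with $\Ry$ replaced by $\Ry r^2$. Let $(\bar u,\bar\tau)$ be the rescaling of $(u^{[n]},\tau^{[n]})$. The $L^\infty\cap\dot H^1$ norms of $\nb\bar u$ and $\bar\tau$ are unchanged. By \eqref{tame} and \eqref{ind},
\[
\|\nb^3\bar\tau\|_{L^\infty_tL^2}+\|\nb^4\bar u\|_{L^2_tL^2}\le e^{CK^2}r^2r_n^{-2}=e^{CK^2}\vartheta^2 .
\]
Interpolation with the $\dot H^1$ bounds gives
\begin{equation}\label{slow}
\|\nb\bar\tau\|_{L^\infty_t(L^\infty\cap\dot H^1\cap\dot H^2)}+\|\nb^2\bar u\|_{L^2_t(L^\infty\cap\dot H^1)}\le e^{CK^2}\vartheta .
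\end{equation}
By \eqref{lin}, the pair $(V,\Theta)=(\bar u+\eps v_n,\bar\tau+\eps\sigma_n)$ satisfies the rescaled system with the additional terms
\begin{align*}
f_1={}&\Ry r^2\eps\,(\pr_tv_n+V\cdot\nb v_n+v_n\cdot\nb\bar u),\\
f_2={}&\eps\Big((\bar u-Ax)\cdot\nb\sigma_n+v_n\cdot\nb\bar\tau+[\sigma_n,W(\bar u)]+[\bar\tau-\bar\tau(t,0),W(v_n)]\Big)\\
&+\eps^2\big(v_n\cdot\nb\sigma_n+[\sigma_n,W(v_n)]\big).
\end{align*}
Here $\bar u(t,0)=0$, $\nb\bar u(t,0)=A$ and $W(\bar u)(t,0)=0$. We estimate these terms in $L^{4/3}\cap H^2$ by Taylor's formula, \eqref{decay} and \eqref{slow}. Since $r\le\vartheta$ and $\eps\le\vartheta$, this gives
\[
(\Ry r^2)^{-1/2}\|f_1\|_{L^2_tY}+\|f_2\|_{L^2_tY}\le e^{CK^2}Z^2\eps\vartheta .
\]
Write the rescaling of $(u^{[n+1]},\tau^{[n+1]})$ as $(V+w,\Theta+\zeta)$. Then $w(0)=-\eps v_n(0)$ and $\zeta(0)=0$. In Lemma \ref{stab}, applied with $\Ry r^2$, we thus have $E(0)\les(Z\eps\vartheta)^2$. As long as $E\le1$, the coefficient of $E$ has time integral $O(K^2)$. Gronwall's inequality yields
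\begin{equation}\label{err}
\sup_tE^{1/2}+\|\nb w\|_{L^2_tY}\le e^{CK^2}Z^2\eps\vartheta\le\eps\eta^2 .
\end{equation}
By \eqref{tame}, the new solution therefore exists on all of $[0,T^+]$. In the original variables, the error has $\cN_{T^+}$ norm at most $\eps\eta$.

\medskip\noindent{\em Step 3: closing the induction.}
The difference between $(u^{[n+1]},\tau^{[n+1]})$ and $(u,\tau)$ is a sum of at most $N$ rescaled packets and as many errors. By \eqref{supp}, the rescaled packets have disjoint Fourier supports, so they are orthogonal in $H^1$. Using \eqref{amp} for the $L^\infty$ norms, we get
\begin{equation}\label{sum}
\begin{aligned}
\cN_{T^+}(u^{[n+1]}-u,\tau^{[n+1]}-\tau)&\les m+ZmN^{-1/2}+m\eta,\\
\cN_{t_0}(u^{[n+1]}-u,\tau^{[n+1]}-\tau)&\les me^{-G/4}+ZmN^{-1/2}+m\eta .
\end{aligned}
\end{equation}
For large $N$, the first line is $O(\Gm^{5.4})$, which gives the first bound in \eqref{ind}. By \eqref{resp} and \eqref{err},
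\[
\delta_{n+1}\le(1+\eps\Xi)\delta_n+3\eps\Xi\eta+e_n,\qquad e_n:=\|a((n+1)\eps)-a(n\eps)-\eps\pr_\rho a(n\eps)\|_{L^2}.
\]
The path is piecewise $C^1$, so $\sum_{j<N}e_j\to0$ as $N\to\infty$. Since $\delta_0=0$, for large $N$ we obtain
\[
\delta_{n+1}\le e^{\Xi^2}\Big(3\Xi^2\eta+\sum_{j<N}e_j\Big)\le\frac1{2\Xi}.
\]
The conditions imposed on $N$ do not depend on $n$, so the induction is complete. By Proposition \ref{P1}(i), $(u^+,\tau^+):=(u^{[N]},\tau^{[N]})$ is admissible of size $\Gm$ and has the required plateau.

\medskip\noindent{\em Step 4: the size of $F$.}
By \eqref{sum}, the first term in \eqref{small} is $o(\Lm^{-1})$ for large $N$. We have $F=\eps\sum_{n<N}\sigma_n(0,\cdot/r_{n+1})$. Since $\sigma_n(0,0)=0$, \eqref{amp} and \eqref{decay} give
\[
|\sigma_n(0,x)|\les\min\{e^{-G/4},\,Z|x|,\,Z/|x|\}.
\]
For each $x$, at most one $n$ satisfies $Z^{-2}\le|x|/r_{n+1}\le Z^2$. The other terms of the sum are bounded by geometric series with total $O(Z^{-1})$. Hence $\|F\|_{L^\infty}\les\eps e^{-G/4}$. Also $\|\nb F\|_{L^\infty}\les\eps Z/r_N$. The modulus of continuity of $F$ at distance $h$ is therefore $O(\eps e^{-G/4}\min\{1,Z^2h/r_N\})$. For large $N$, its Dini integral is at most
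\[
C\eps e^{-G/4}\log\frac{Z^2}{r_N}=C\,\frac mN\,e^{-G/4}\Big(2\Xi^5+N\Xi^6+\log\frac1{r_0}\Big)\les\Xi^7e^{-G/4}=\Xi^{-243}.
\]
Each dyadic annulus meets the Fourier support of at most one rescaled packet. Thus $\|F\|_{B^1_{2,q}}\les Z\eps N^{1/q}$ for $1<q\le2$, and this tends to zero as $N\to\infty$. This covers both the $H^1$ norm and the Besov norm in \eqref{small}. Finally, the uniform Schwartz bounds give $\|F\|_{C^k(\{|x|\ge1/k\})}\le C(k,\Lm)\,r_0$. Choosing first $r_0$ small and then $N$ large, we obtain \eqref{small}.
\end{proof}

\section{Proof of Theorem \ref{main}}
\noindent We now iterate Proposition \ref{P2}, starting from a fluid at rest.

\begin{proof}[Proof of Theorem \ref{main} and Corollary \ref{cor}]
Let $\Phi\in C_c^\infty(\R^2)$ be even in each variable and equal to $\frac12(x_2^2-x_1^2)$ near the origin. For large $\Lm_0$, set
\[
\tau^\flat=\frac32\Lm_0\begin{pmatrix}\pr_2^2\Phi&-\pr_1\pr_2\Phi\\-\pr_1\pr_2\Phi&\pr_1^2\Phi\end{pmatrix},\qquad T^{(0)}=\frac{(\log\Lm_0)^2}{\Lm_0}<\epsilon_0 .
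\]
Since $\dv\tau^\flat=0$, the pair $(u^0,\tau^0)=(0,e^{-\lambda t}\tau^\flat)$ solves \eqref{sys}. It has $a=0$ and $M=\frac32\Lm_0e^{-\lambda t}$. So it is admissible of size $\Lm_0$, with plateau $[0,T^{(0)}]$.

Apply Proposition \ref{P2} successively with $k=1,2,\dots$. We obtain admissible solutions $(u^k,\tau^k)$ of sizes $\Lm_k=\Lm_{k-1}^{1000}$, with plateaus $[t^{(k)},T^{(k)}]$ of sign $(-1)^k$. The plateaus are nested, their lengths tend to zero, and $t^{(k)}$ is strictly increasing. Hence $t^{(k)}\uparrow T_*$ for some $T_*\in(0,\epsilon_0)$, and $T_*\le T^{(k)}$ for every $k$.

By \eqref{small}, $\tau^k(0)$ converges to some $\tau_0$ in $\cD$, in $B^1_{2,q}$ for every $q>1$, and in $C^\infty(\R^2\setminus\{0\})$. Moreover $\|\tau_0-\tau^\flat\|_{\cD}\le2/\Lm_0<\epsilon_0$. Since $|\tau^k(t^{(k)},0)|\ge\Lm_k$, Corollary \ref{cor} follows.

Fix $j$. By \eqref{small},
\[
\sum_{k\ge j}\cN_{t^{(j)}}(u^{k+1}-u^k,\tau^{k+1}-\tau^k)\le2/\Lm_j .
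\]
The $L^2$ estimate for the difference of two momentum equations then shows that $u^k$ also converges in $C([0,t^{(j)}];L^2)$. The limit $(u,\tau)$ is thus a strong solution with data $(0,\tau_0)$ on $[0,T]$ for every $T<T_*$. It is the only one, by Proposition \ref{LWP}. The same bound gives
\[
(-1)^j\,\tfrac12(\tau_{11}-\tau_{22})(t^{(j)},0)\ge\Lm_j-2/\Lm_j\longrightarrow\infty .
\]
This proves the assertions on the upper and lower limits. Finally, \eqref{Meq} passes to the limit, and shows that $M$ would be bounded if $\int_0^{T_*}|\nb u(t,0)|\,dt$ were finite. Multiplying the stresses by $1-\omega$ returns us to \eqref{OB} and completes the proof.
\end{proof}

\end{document}
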